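# Absence of Fourier's law in 2D harmonic lattices with missing bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an $N\times N$ harmonic lattice with free ends between two Langevin baths, each bond being missing with probability $\gamma$. We prove that no defect density gives a finite, nonzero conductivity. For $\gamma<1/2$ the conductivity grows at least like $N^{1/3}$, up to logarithms, and the bulk Kubo conductivity is infinite. For $\gamma\ge1/2$, including the percolation threshold, it tends to zero.

Whether static disorder alone can produce Fourier's law is a basic question about insulating solids. In one dimension it is well understood. The ordered harmonic chain conducts ballistically [1]. Random masses give a conductivity of order $N^{1/2}$ or $N^{-1/2}$, depending on the boundaries [2,3].

In two dimensions the evidence has been numerical or heuristic. Yang and Yang [4] simulated lattices of up to $111^2$ sites with missing bonds and reported finite conduction for $\gamma>0.26$; see also [5]. For random masses, Lee and Dhar [6] observed a divergence. Chaudhuri et al. [7] predicted the growth $N^{1/3}$ for free ends.

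The issue is the mean free path of long waves. Rayleigh's law predicts the length $\omega^{-3}$ at frequency $\omega$. Long-time homogenization of uniformly elliptic media reaches almost $\omega^{-2}$ [8], which is not enough to force a divergence. Missing bonds also destroy ellipticity.

This paper reaches the Rayleigh length, up to logarithms, for every $\gamma<1/2$, and gives a separate argument at $\gamma=1/2$. We use the regularity theorem of Armstrong and Dario [9]. Estimating fluctuations one bond at a time is an idea of Naddaf–Spencer and Gloria–Otto [10]. Black, Drogin and Hernández [11] used resolvent concentration for the weakly disordered Anderson model. At the threshold we use local surgery in the manner of Aizenman and Grimmett [12], and the known link between scarce pivotal bonds and six arms [13].

Consider sites $x=(x_1,x_2)$ with $1\le x_1\le N$ and $x_2\in\mathbb Z_N$. Nearest-neighbour bonds are independently missing ($a_e=0$) with probability $\gamma$ and otherwise open ($a_e=1$). The Hamiltonian is
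$$\tfrac12\sum_xp_x^2+\tfrac12\sum_{e=xy}a_e(q_x-q_y)^2=\tfrac12\|p\|^2+\tfrac12\langle q,Kq\rangle .$$
Let $P_1,P_N$ project on the end columns, and put $P=P_1+P_N$. These columns feel friction $\lambda>0$ and white noise at temperatures $T_1,T_2$. The total steady current is $(T_1-T_2)\kappa_N$, where [2,7]
$$\kappa_N=\frac1{2\pi}\int_0^\infty\mathcal T\,d\omega,\qquad \mathcal T=4\alpha^2\|P_N\mathcal GP_1\|_{\rm HS}^2,\qquad \mathcal G=(K-\omega^2-i\alpha P)^{-1},\tag{1}$$
and $\alpha=\lambda\omega$. The inverse exists for all but finitely many $\omega$. As the sample is square, $\kappa_N$ is its conductivity.

A second observable involves neither baths nor boundaries. With $H$ the force matrix of the infinite diluted lattice, the harmonic Kubo conductivity [14], with Lorentzian broadening $\eta$ in $\omega^2$, is
$$\kappa_{\rm bulk}(\eta)=\frac{\eta^2}\pi\int_0^\infty\sum_xx_1^2\,\mathbb E\big|(H-\omega^2-i\eta)^{-1}(x,0)\big|^2d\omega .$$

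**Theorem.** *With constants depending only on $\gamma$ and $\lambda$:*

*(a) If $0<\gamma<1/2$, then for large $N$ and small $\eta$,*
$$\mathbb P\Big(\kappa_N\ge\frac{N^{1/3}}{(\log N)^C}\Big)\ge1-\frac1{\log N},\qquad \kappa_{\rm bulk}(\eta)\ge\frac{\eta^{-1/4}}{|\log\eta|^C}.$$

*(b) If $\gamma=1/2$, then $\mathbb E\kappa_N\to0$.*

*(c) If $\gamma>1/2$, then $\mathbb E\kappa_N\le Ce^{-cN}$.*

The simulations in [4] used Nosé–Hoover baths and springs to fixed walls. Our proofs of (b) and (c) allow such springs, but the bound on $\kappa_N$ in (a) requires free ends.

We begin with two facts valid for every configuration. Since $\mathcal G-\mathcal G^*=2i\alpha\mathcal G^*P\mathcal G$, the symmetric matrix $S=1+2i\alpha P\mathcal GP$ is unitary on the end columns. Hence
$$F=P_1-S^*P_1S\quad\text{satisfies}\quad\|F\|\le1,\quad\|F\|_{\rm HS}^2=2\mathcal T.\tag{2}$$
Next, the noiseless damped motion started from $q=0$, $p=f$ dissipates at most $\|f\|^2/2$. Plancherel's theorem gives
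$$\lambda\int_0^\infty\omega^2\|P\mathcal Gf\|^2d\omega\le\pi\|f\|^2.\tag{3}$$
In particular $\kappa_N\le2\lambda N$. Part (c) follows, because $\kappa_N=0$ unless an open path joins the ends, and subcritical connection probabilities decay exponentially [15].

**Proof of (b).** A *cut* is a simple dual circuit winding around the cylinder. Its *links* are the open bonds it crosses. Let $\nu$ be the least number of links in a cut. By Menger's theorem, $\nu$ is also the largest number of bond-disjoint open crossings. The Russo–Seymour–Welsh and BK inequalities [15] give $\mathbb P(\nu>d)\le e^{-cd}$. The same bound holds for cuts confined to the middle half of the cylinder.

Deleting the links of a minimal cut changes $\mathcal G$ by rank at most $\nu$ and disconnects the ends. As $S$ is unitary, $\mathcal T\le\nu$. For $\omega\ge4$, expansion in powers of $K$ gives $\|P_N\mathcal GP_1\|\le2^{2-N}\omega^{-2}$. These frequencies therefore contribute $o(1)$, and $\kappa_N\le\nu+o(1)$.

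*Combs block the current.* A comb is a horizontal open path $y_0,\dots,y_{h+1}$ such that the only other open bonds at $y_1,\dots,y_h$ lead up to single dangling sites. Put $s_j=1$ if $y_j$ has such a tooth, and $s_j=0$ otherwise. Along the comb a wave satisfies
$$u_{j+1}=\Big(2-\omega^2-\frac{s_j\omega^2}{1-\omega^2}\Big)u_j-u_{j-1}.$$
Let $\Phi_h(\omega)\in SL_2(\mathbb R)$ be the transfer matrix. For independent fair $s_j$ and $\omega\ne0,1$, Furstenberg's theorem gives a positive Lyapunov exponent [16]. By Fubini's theorem we can fix one sequence $(s_j)$ with
$$\tau_h=\int_0^4\|\Phi_h\|^{-1}d\omega\to0.$$
Call a bond *blocked* if it is the bond $y_0y_1$ of a copy of this comb.

Suppose a cut far from the ends has at most $d$ links, all blocked. For $x$ in the first column let $u=2\sqrt\alpha\,\mathcal G\delta_x$. By flux conservation, $\alpha\|P_Nu\|^2$ is a signed sum of the quantities $\operatorname{Im}\bar u_0u_1$ over the links.

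For each link, the real and imaginary parts of $(u_0,u_1)$ form a $2\times2$ matrix $B$ with $|\det B|=|\operatorname{Im}\bar u_0u_1|$. Moreover $|\det B|\,\|\Phi_h\|\le\|B\|\,\|\Phi_hB\|$. Summing over $x$ gives $\mathcal T\le\rho/\|\Phi_h\|$, where $\rho$ is a sum of at most $4d$ terms $4\alpha\|P\mathcal G\delta_y\|^2$.

By (3), $\int\omega\rho\,d\omega\le Cd$. Since also $\mathcal T\le d$, Cauchy–Schwarz gives
$$\int_0^4\mathcal T\le d\omega_0+\int_{\omega_0}^4\Big(\frac{d\rho}{\|\Phi_h\|}\Big)^{1/2}\le Cd\,\tau_h^{1/3}\qquad(\omega_0=\tau_h^{1/3}).\tag{4}$$
It remains to find such a cut.

*Choice of a band.* Fix $d,h,L$. For $0\le j\le L$, let $U_j$ be the least number of unblocked links among cuts that have at most $d$ links and lie in the band
$$|x_1-N/2|\le N/4+jN/(8L).$$
Put $U_j=\infty$ if there is no such cut. If $U_0<\infty$, this nonincreasing sequence drops at most $d$ times. So we can fix $j<L$ with $\mathbb P(U_0<\infty,\ U_j\ne U_{j+1})\le d/L$. Write $U=U_{j+1}$.

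*Few sites can improve the cut.* A *gate* is the following configuration in a square of radius $r=10h$. All boundary bonds are open except two, $f_1$ and $f_2$. The open interior bonds form a single path joining the two boundary arcs, together with teeth that make a piece of this path a copy of our comb.

A gate exists whenever $f_1,f_2$ do not meet at a corner. There is a dual path through it from $f_1$ to $f_2$ whose only link is blocked. Also, every cut that enters a gate has a link in it.

Call $x$ *useful* if installing some gate centred at $x$ lowers $U$. In the new configuration, any optimal cut has a link within distance $2r$ of $x$, since otherwise it would have been equally good before. The new configuration thus determines $x$ and the old configuration up to $C(d,h)$ choices. All configurations are equally likely, so
$$\mathbb E\,\#\{\text{useful sites}\}\le C(d,h).\tag{5}$$

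*An unblocked link produces many useful sites.* Suppose $1\le U_j=U<\infty$. Take an optimal cut $\Gamma$ in band $j$ and an unblocked link $e$ of it. Around $e$ consider the square annuli with radii $2\Lambda^i$ and $\Lambda^{i+1}$ lying between $10r$ and $N/(20L)$, where $\Lambda$ is a large constant. Call an annulus *clean* if it contains no useful site and is farther than $2r$ from all links of $\Gamma$.

Consider a clean annulus. Some excursion of $\Gamma$ from its inner square winds around the cylinder when closed inside that square. The two ends of this excursion are disjoint dual arms without links, and they divide the annulus into two sectors. We claim that each sector has two vertex-disjoint open crossings.

Otherwise Menger's theorem and duality give a dual path across the sector whose links all touch one site $x$. Joining it to the excursion, we extract a cut $\Gamma'$ whose other links are links of $\Gamma$ different from $e$. By optimality, $\Gamma'$ does have a link at $x$.

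Take a winding excursion of $\Gamma'$ from the square of radius $r$ around $x$. Its end bonds $f_1,f_2$ do not meet at a corner, since $\Gamma'$ is simple and reaches the centre. The corresponding gate completes it to a cut with at most $d$ links, of which at most $U-1$ are unblocked. So $x$ is useful, a contradiction.

A clean annulus thus has six arms, of types open, open, dual, open, open, dual. Five arms of types open, open, dual, open, dual have probability at most $C\Lambda^{-2}$ [17, Corollary A.8]. Reimer's inequality and the one-arm bound [15] then bound the six-arm probability by $\Lambda^{-2-c}$ for large $\Lambda$.

If there are at most $n$ useful sites, all but $2(n+d)$ annuli are clean. Arm events in different annuli are independent. Summing over $e$ and the exceptional annuli bounds the probability of this situation by
$$C(d,h,L,n)\,N^2(\log N)^{2(n+d)}N^{-2-c}\to0.$$
With (5), we obtain
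$$\limsup_N\mathbb P(U\ne0)\le e^{-cd}+d/L+C(d,h)/n.$$
Use (4) when $U=0$, and $\kappa_N\le\nu+o(1)$ with $\mathbb E\nu^2\le C$ otherwise. Letting $n,L\to\infty$ gives
$$\limsup_N\mathbb E\kappa_N\le Cd\,\tau_h^{1/3}+Ce^{-cd/2}.$$
Now let $h\to\infty$ and then $d\to\infty$. ∎

We turn to $0<\gamma<1/2$. Choose $\sigma$ between $(\log N)^{-A}$ and twice this value, where $A$ is a large constant. Set
$$\varepsilon=(\sigma^4/N)^{1/3},\qquad\eta=\varepsilon^4/\sigma^2=\sigma^2\varepsilon/N,\qquad R=1/\varepsilon .$$
We write $X\lesssim Y$ if $X\le(\log N)^CY$ for large $N$, with $C$ **independent of $A$**. Thus a quantity $\lesssim\sigma$ can be made smaller than any prescribed negative power of $\log N$.

Let $H$ now be the force matrix on the diluted torus $\mathbb Z_{N^3}\times\mathbb Z_W$, where $W=N$ or $N^3$, and put $V=N^3W$. Let $\mathcal C$ be the union of the clusters with more than $\ell=\lceil(\log N)^{C_0}\rceil$ sites, for a large $C_0(\gamma)$. The density $\theta=\mathbb P(0\in\mathcal C)$ is bounded below.

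Let $\Pi$ average over the centred square of odd side $b\simeq\varepsilon^{-2/3}$. Write $B(o,r)$ for the square of radius $r$ around $o$, and $\|\cdot\|_B$ for the $\ell^2$ norm on $B$. For a large constant $C_1$, put
$$M_o(u)=\varepsilon^2\|u\|_{B(o,C_1R)}+\|Hu\|_{B(o,C_1R)}.$$

**Lemma.** *There is an event $\Omega$ with $\mathbb P(\Omega^c)\le e^{-\log^3N}$ on which the following hold. Every square of side $\ell$ meets $\mathcal C$, and every cluster in $\mathcal C$ has more than $2\ell$ sites. If $u$ is supported on $\mathcal C$, and $x,x'\in\mathcal C$ and $y$ all lie in $B(o,2R)$, then*
$$|u(x)-u(x')|\lesssim|x-x'|M_o(u),\qquad\varepsilon|u(x)|\lesssim M_o(u),\tag{6}$$
$$|\Pi u(y)-\theta u(x)|\lesssim(|x-y|+b)M_o(u).\tag{7}$$

*Proof.* Couple each square of radius $\sqrt N$ with percolation on $\mathbb Z^2$. Outside an event of the stated probability, the following hold throughout these squares.

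1. The set $\mathcal C$ agrees with the infinite cluster and meets every square of side $\ell$. This follows from exponential decay in the dual lattice [15].
2. $|\Pi1_{\mathcal C}-\theta|\le b^{-1/2}$. This is the bounded differences inequality, as one bond changes the average by at most $C\ell^2/b^2$.
3. Sites $x,x'\in\mathcal C$ are joined by an open path of length at most $C(|x-x'|+\ell)$. By [18], the probability that two distant sites are connected, but by no path of length at most $C|x-x'|$, decays exponentially in $|x-x'|$. Closer pairs are joined through a third site, using item 1.
4. If $Hg=0$ on $\mathcal C\cap B(x,r)$, with $2\ell\le r\le2R$, then $|g(x)-g(x')|\lesssim r^{-2}\|g\|_{B(x,r)}$ for open bonds $xx'$ of $\mathcal C$.

Item 4 comes from [9, Theorem 2(iii), $k=0$]. That theorem provides a scale $\mathcal X$ with a stretched exponential tail. For $\mathcal X\le r'\le r/2$, the root mean square of $g$ minus a constant on $\mathcal C\cap B(x,r')$ is at most $Cr'/r$ times that of $g$ on $\mathcal C\cap B(x,r)$. We take $r'=\ell$.

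By items 1 and 3, each site of $\mathcal C\cap B(x,r)$ has an open path leaving this square that has length $\lesssim r$ and stays within distance $\lesssim1$ of its row. Cauchy–Schwarz along these paths gives $\|v\|^2\lesssim r^2\langle v,Hv\rangle$ for $v$ supported on $\mathcal C\cap B(x,r)$. Hence the function $v_r$ supported on that set and solving $Hv_r=Hu$ there obeys $\|v_r\|\lesssim r^2\|Hu\|_{B(x,r)}$.

Using dyadic radii from $2\ell$ to $r_*\in[R,2R]$, write
$$u=(u-v_{r_*})+\sum_{r<r_*}(v_{2r}-v_r)+v_{2\ell}.$$
The first term is harmonic in $B(x,r_*)$, and $v_{2r}-v_r$ is harmonic in $B(x,r)$. By item 4, the increment of $u$ across an open bond at $x$ is
$$\lesssim\varepsilon^2\|u\|_{B(x,2R)}+\|Hu\|_{B(x,2R)}.$$
Item 3 now gives the first part of (6), even in $B(o,3R)$. Averaging over $x'$ gives the second part. Item 2 and $b^{-1/2}/\varepsilon\simeq b$ then give (7). ∎

Below we omit exceptional events from expectations when their probability is smaller than every power of $N$. All quantities concerned are polynomially bounded.

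For $z=E+i\eta$ and a plane wave $e_k(x)=e^{ik\cdot x}$, define
$$G(z)=1_{\mathcal C}(H-z)^{-1},\qquad w_k=\eta G(z)e_k,\qquad[u]^2=V^{-1}\mathbb E\|u\|^2.$$
Translation invariance gives $\mathbb Ew_k=m(k)e_k$ for a number $m(k)$, and $\mathbb E|w_k(x)|^2=[w_k]^2$. The resolvent identity gives
$$|m(k)|^2\le[w_k]^2=\operatorname{Im}m(k)\le1.\tag{8}$$
The next statement says that long waves remain coherent and have a sharp resonance.

**Proposition.** *For large $A$ there is a set $\mathcal E\subset[\varepsilon^2,2\varepsilon^2]$ of measure at least $\varepsilon^2/2$ such that, for $E\in\mathcal E$:*

*(i) For every $k$, $[\theta w_k-m(k)1_{\mathcal C}e_k]\lesssim\sigma(1+|k|^2/\varepsilon^2)[w_k]$.*

*(ii) For at least $c\varepsilon W$ values of $k_2\in[-\varepsilon,\varepsilon]$, there is a run of $\lesssim\eta N^3/\varepsilon$ consecutive values of $k_1$, with $|k|\lesssim\varepsilon$, along which $|m|$ falls by at least $\theta/6$.*

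We first deduce the heat current from it.

**Proof of (a).** Let $\delta=2\pi/N^3$ and $k'=k+(\delta,0)$. Put $w=w_k$ and $w'=\eta G(\bar z)e_{k'}=\overline{w_{-k'}}$. Their mixed flux between columns $n$ and $n+1$ is
$$J_n=\sum_{x_1=n}a_{xy}\big(\overline{w'(y)}w(x)-\overline{w'(x)}w(y)\big),\qquad y=x+(1,0).$$
Green's formula gives
$$J_n-J_{n-1}=\eta\sum_{x_1=n}\big(\overline{w'}e_k-\overline{e_{k'}}w\big)(x).\tag{9}$$
Since $\mathbb EJ_n=e^{-i\delta n}\mathbb EJ_0$ and $\mathbb Ew'=\overline{m(k')}e_{k'}$, it follows that
$$(1-e^{i\delta})\,\mathbb EJ_0=\eta W\big(m(k')-m(k)\big).\tag{10}$$
Take $W=N$ and $E\in\mathcal E$, and choose the largest step in each run of (ii). This gives a set $\mathcal K$ of order $\varepsilon N$ wave vectors, with distinct $k_2$, such that
$$\mathbb E\sum_{k\in\mathcal K}|J_0|\gtrsim(\varepsilon N)^2.\tag{11}$$

*The sample must transmit this flux.* Regard columns $1,\dots,N$ as our sample, and let $\omega^2\in[E,E+\eta]$. For $u$ on the torus, let $\varphi=Ku-Hu$ be the force exerted on the end columns from outside. Define incoming and outgoing amplitudes
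$$I(u)=\frac{\varphi-i\alpha Pu}{2\sqrt\alpha},\qquad O(u)=\frac{\varphi+i\alpha Pu}{2\sqrt\alpha}.$$
On the sample, $u=\mathcal G\big(2\sqrt\alpha\,I(u)+(H-\omega^2)u\big)$. Therefore
$$O(u)=SI(u)+\zeta(u),\qquad\zeta(u)=i\sqrt\alpha\,P\mathcal G\big((H-\omega^2)u|_{\rm sample}\big).$$
Write $I,O,\zeta$ for the amplitudes of $w$, and use primes for $w'$. Direct expansion gives $\frac i2J_0=\langle I',P_1I\rangle-\langle O',P_1O\rangle$. Hence
$$\tfrac12|J_0|\le|\langle I',FI\rangle|+\|I'\|\|\zeta\|+\|\zeta'\|\|I\|+\|\zeta'\|\|\zeta\|.\tag{12}$$

Now $(H-\omega^2)w=\eta1_{\mathcal C}e_k+(z-\omega^2)w$. Apply (3) to each of these two vectors. The average of $\mathbb E\|\zeta\|^2$ over $\omega^2\in[E,E+\eta]$ is then at most $C\eta N^2=C\sigma^2\varepsilon N$. The same holds for $\zeta'$.

Let $Z$ be the union of the columns within distance $C_1R$ of the sample's ends, so that $|Z|\le CN/\varepsilon$. On $\Omega$, (6) gives, for $u$ supported on $\mathcal C$,
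$$\|I(u)\|^2\lesssim\varepsilon^2\big(\|u\|_Z^2+\|\varepsilon^{-2}Hu\|_Z^2\big).$$
So $I(u)$ is a linear function of $(u,\varepsilon^{-2}Hu)|_Z$. Extend it to $\ell^2(Z)\oplus\ell^2(Z)$ with norm $\lesssim\varepsilon$.

By (i), the pair $(w,\varepsilon^{-2}Hw)$ differs from $\theta^{-1}m(k)(1,z/\varepsilon^2)1_{\mathcal C}e_k$ by a term of mean square $\lesssim\sigma^2$ at each site. Consequently
$$I=m(k)\,\Theta(e_k|_Z)+\xi,\qquad\|\Theta\|\lesssim\varepsilon,\qquad\mathbb E\|\xi\|^2\lesssim\sigma^2\varepsilon N,$$
where the random operator $\Theta$ does not depend on $k$. There is a similar formula for $I'$, with an operator $\Theta'$. In particular $\mathbb E\|I\|^2+\mathbb E\|I'\|^2\lesssim\varepsilon N$.

The vectors $e_k|_Z$, $k\in\mathcal K$, are orthogonal, and so are the vectors $e_{k'}|_Z$. By (2),
$$\sum_{k\in\mathcal K}|\langle\Theta'e_{k'},F\Theta e_k\rangle|\le|Z|\,|\mathcal K|^{1/2}\|\Theta'^*F\Theta\|_{\rm HS}\lesssim(\varepsilon N)^{3/2}\mathcal T^{1/2}.$$
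After averaging over the frequency window, all other terms in (12) have expectation $\lesssim\sigma\varepsilon N$ for each $k$.

Apply this to the independent samples in columns $jN+1,\dots,(j+1)N$, for $0\le j<\lceil\log^2N\rceil$. By (9), $\mathbb E|J_{jN}-J_0|\lesssim\sigma^2\varepsilon N$. Let $\overline{\mathcal T}_j(E)$ be the transmission of sample $j$ averaged over $\omega^2\in[E,E+\eta]$. Then (11) yields
$$(\varepsilon N)^2\lesssim(\varepsilon N)^{3/2}\,\mathbb E\min_j\overline{\mathcal T}_j(E)^{1/2}+\sigma(\varepsilon N)^2.$$
For large $A$ the last term can be absorbed. Integrate over $\mathcal E$, and use Cauchy–Schwarz with $\int_{\mathcal E}\overline{\mathcal T}_j\,dE\le C\varepsilon\kappa_N^{(j)}$. This gives
$$\mathbb E\min_j(\kappa_N^{(j)})^{1/2}\gtrsim\varepsilon N^{1/2}.$$
With $A$ now fixed, the left side is at least $2\sqrt g$, where $g=N^{1/3}(\log N)^{-C}$. Since $\kappa_N\le2\lambda N$, independence gives
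$$\mathbb P(\kappa_N\ge g)^{\lceil\log^2N\rceil}\ge1/N.$$
This proves the first assertion.

*The bulk conductivity.* Take $W=N^3$. Parseval's identity, followed by Cauchy–Schwarz along each run in (ii), gives
$$\eta^2\sum_xx_1^2\,\mathbb E|G(x,0)|^2\ge\frac1{\delta^2V}\sum_k|m(k')-m(k)|^2\gtrsim\frac{\varepsilon^2}\eta .$$
Dropping the factor $1_{\mathcal C}$ increases the left side. Replacing the torus by $\mathbb Z^2$ causes an exponentially small error, by the Combes–Thomas bound $C\eta^{-1}e^{-c\eta|x|}$ on the resolvent and $\eta N^3\ge N$. Integrating over $\omega^2\in\mathcal E$ gives
$$\kappa_{\rm bulk}(\eta)\gtrsim\varepsilon^3/\eta=\sigma^{3/2}\eta^{-1/4}.$$
Every small $\eta$ arises from some admissible $N$ and $\sigma$. ∎

It remains to examine the propagation of the waves.

**Proof of the Proposition.** In Steps 1 and 2, let $z=E+it$ with $E\in[\varepsilon^2,2\varepsilon^2]$ and $\eta\le t\le2\varepsilon^2$. For $u=Gf$ we have $Hu=zu+1_{\mathcal C}f$, so
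$$M_o(u)\lesssim\varepsilon\|u\|_\infty+\|f\|,\qquad\sum_oM_o(u)^2\lesssim\varepsilon^2\|u\|^2+\varepsilon^{-2}\|f\|^2.$$
On $\Omega$, (7) and $b\varepsilon\simeq\varepsilon^{1/3}$ therefore give
$$\|u\|_\infty\lesssim\|\Pi u\|_\infty+b\|f\|,\qquad\|\theta u-1_{\mathcal C}\Pi u\|\lesssim b\varepsilon\big(\|u\|+\varepsilon^{-2}\|f\|\big).\tag{13}$$
Let $Q(t)=\max_x\|G\delta_x\|$. As $G$ is symmetric, this is its norm from $\ell^2$ to $\ell^\infty$.

*Step 1: deleting one bond.* A superscript $e$ denotes deletion of the open bond $e$. The Efron–Stein inequality states that
$$\mathbb E\|X-\mathbb EX\|^2\le\gamma\,\mathbb E\sum_{e\ \rm open}\|X^e-X\|^2.\tag{14}$$
Suppose the configuration and all its one-bond deletions lie in $\Omega$ and satisfy $Q(t)\lesssim t^{-1/2}$. We claim that for fixed $f$ and $u=Gf$,
$$\sum_{e\ \rm open}\|\Pi(u^e-u)\|^2\lesssim\sigma^2\|u\|^2+\|f\|^2/t.\tag{15}$$
For $e=xy$ and $D=\mathcal C\setminus\mathcal C^e$, the resolvent identity reads
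$$u^e-u=\big(u(x)-u(y)\big)\,G^e(\delta_x-\delta_y)-1_Du.$$
There are three cases.

* Both ends lie in $\mathcal C^e$. Then $D$ is empty, and (6) gives $\|G^e(\delta_x-\delta_y)\|\lesssim\varepsilon Q^e+1\lesssim\varepsilon t^{-1/2}$. Since $\langle u,Hu\rangle\le2\varepsilon^2\|u\|^2+\|u\|\|f\|$, these bonds contribute $\lesssim(\varepsilon^4\|u\|^2+\|f\|^2)/t$.
* Only $x$ lies in $\mathcal C^e$. Then $D$ is a dangling cluster of at most $\ell$ sites, and $|u(y)-u(x)|=|\sum_DHu|\lesssim\varepsilon^2\|u\|_D+\|f\|_D$. Also $\|G^e(\delta_x-\delta_y)\|\lesssim t^{-1/2}$ and $\|\Pi1_Du\|\lesssim\|u\|_D/b$. Each site belongs to $\lesssim1$ such sets $D$. The contribution is as before, with an additional $b^{-2}\|u\|^2$.
* Neither end lies in $\mathcal C^e$. Then the cluster of $e$ has at most $2\ell$ sites. It lies outside $\mathcal C$, and $u^e=u$.

As $\varepsilon^4/t$ and $b^{-2}$ are at most $\sigma^2$, (15) follows.

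*Step 2: the bound on $Q$.* For $t\ge\varepsilon^2$, (6) and $\|G\|\le1/t$ give $Q\lesssim1/\varepsilon$ on $\Omega$. For all $t\le2\varepsilon^2$ and real $s$,
$$\int_{\varepsilon^2}^{2\varepsilon^2}\frac{t\,dE}{(s-E)^2+t^2}\le\frac{C\varepsilon^4}{(s-\varepsilon^2)^2+\varepsilon^4}.$$
The spectral theorem thus gives $\int t\,\mathbb E\|G\delta_0\|^2dE\lesssim\varepsilon^2$. There are $O(\log N)$ scales $t=2^j\eta\le2\varepsilon^2$. By Markov's inequality, there is a set $\mathcal E$ of the required measure on which
$$\mathbb E\|G\delta_0\|^2\lesssim1/t\tag{16}$$
at all these scales. Fix $E\in\mathcal E$.

Put $Y_x=\|\Pi G\Pi\delta_x\|+t^{-1/2}$. Since $\|\Pi\delta_x\|=1/b$, (13) gives $\|G\Pi\delta_x\|\lesssim Y_x$ and $Q\lesssim\max_xY_x$ on $\Omega$. By (16), the median of $Y_x$ is $\lesssim t^{-1/2}$. Define
$$\Omega_t=\Omega\cap\{Q(t)\le(\log N)^{C_2}t^{-1/2}\},\qquad p(t)=\mathbb P(\Omega_t^c).$$
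Choose $C_2$, independently of $A$ and $t$, so that $\Omega_t=\Omega$ at the largest scale, and so that $\Omega_t$ occurs whenever $\Omega$ does and every $\log Y_x$ is at most its median plus 1.

The spectral theorem gives $Q(t)\le2Q(2t)$. So Step 1 applies outside an event of probability at most $N^Cp(2t)$, and it gives $\sum_e(Y_x^e-Y_x)^2\lesssim\sigma^2Y_x^2$. For large $A$, the variable $X=\log Y_x$ then satisfies
$$\sum_e(X^e-X)^2\le\beta^2,\qquad\beta=(\log N)^{-4}.$$
For $s$ at least the median of $X$, apply (14) to $\min\{1,(X-s)_+/(2\beta)\}$. Outside the exceptional event, a deletion can change this function only if $X>s-\beta$. Hence
$$\tfrac12\mathbb P(X\ge s+2\beta)\le\tfrac14\mathbb P(X>s-\beta)+N^Cp(2t).$$
Iterate in steps of $3\beta$, as in the Gromov–Milman concentration argument, and sum over $x$. This gives
$$p(t)\le N^C\big(p(2t)+e^{-\log^3N}\big).$$
After $O(\log N)$ scales, $p(\eta)\le e^{C\log^2N-\log^3N}$. So (15) holds at $t=\eta$ outside a negligible event.

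*Step 3: coherence.* From now on $t=\eta$. Let $\mu_k$ be the mean spectral measure of $V^{-1/2}1_{\mathcal C}e_k$. It has mass $\theta$ and first moment at most $|k|^2$, and
$$m(k)=\int\frac{\eta\,d\mu_k(s)}{s-z}.$$
At least half its mass lies in $[0,2|k|^2/\theta]$, so
$$[w_k]\ge\frac{c\eta}{\varepsilon^2+|k|^2}.\tag{17}$$
Apply (13), (14) and (15) with $f=\eta e_k$, and note that $\sqrt\eta=\sigma\eta/\varepsilon^2$. We get
$$[\theta w_k-1_{\mathcal C}\Pi w_k]+[\Pi w_k-m(k)\Pi e_k]\lesssim\sigma\big([w_k]+\eta/\varepsilon^2\big).$$
Together with $|\Pi e_k-e_k|\le Cb|k|$ and (17), this proves (i). For $|k|\lesssim\varepsilon$ and large $A$, (i) and (8) imply
$$\operatorname{Im}m=[w_k]^2=(1+o(1))\,|m|^2/\theta.\tag{18}$$

*Step 4: the resonance.* By Cauchy–Schwarz,
$$-[w_k]\,\mu_k([0,E])^{1/2}\le\operatorname{Re}m\le[w_k]\,\mu_k((E,\infty))^{1/2}.\tag{19}$$
Fix $|k_2|\le\sqrt\theta\,\varepsilon/6$. Since $\mu_k((E,\infty))\le|k|^2/\varepsilon^2$, (18) and (19) give $\operatorname{Re}m\le|m|/4$ at $k_1=0$.

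For $\varepsilon\le k_1\lesssim\varepsilon$, put $u=1_{[0,E]}(H)1_{\mathcal C}e_k$. Then $\mathbb Eu=\mu_k([0,E])e_k$ and $\mathbb EM_0(u)^2\le C\varepsilon^2$. Take $y=(\lfloor1/k_1\rfloor,0)$, and use (7) with a site $x\in\mathcal C$ within distance $\ell$ of the origin. It gives
$$|\Pi u(y)-\Pi u(0)|\lesssim(|y|+b)M_0(u).$$
Taking expectations and using $|e^{ik\cdot y}-1|\ge1/2$, we obtain
$$\mu_k([0,E])\lesssim\varepsilon/k_1+b\varepsilon.$$
Thus $\operatorname{Re}m\ge-|m|/4$ at $k_1\simeq\varepsilon(\log N)^{C_3}$, with $C_3$ independent of $A$.

Between these two values of $k_1$, we have $|m|\gtrsim\eta/\varepsilon^2$ by (17) and (18). By (10) and $\mathbb E|J_0|\le2W$, one step in $k_1$ changes $m$ by at most $2\delta/\eta=o(|m|)$. So at some intermediate point $|\operatorname{Re}m|\le|m|/2$. There (18) forces $|m|\ge\theta/3$.

Finally, Parseval's identity and (16) give
$$\sum_k|m(k)|^2\le V\eta^2\,\mathbb E\|G\delta_0\|^2\lesssim\eta V.$$
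We have considered at least $c\varepsilon W$ values of $k_2$. For at least half of them, $\sum_{k_1}|m|^2\lesssim\eta N^3/\varepsilon$. For these, $|m|$ falls from at least $\theta/3$ to below $\theta/6$ within $\lesssim\eta N^3/\varepsilon$ steps. Meanwhile $k_1$ moves by $\lesssim\eta/\varepsilon$, which is much less than $\varepsilon$. This proves (ii). ∎

In conclusion, the transition in this lattice occurs at $\gamma=1/2$, and it goes directly from infinite to zero conductivity. For smaller $\gamma$, including the range $0.26<\gamma<1/2$, waves with frequency near $N^{-1/3}$ cross the whole sample. At the threshold, dangling sites reflect the few channels that remain. The exponent $1/3$ agrees with the kinetic prediction [7]. We have not proved a matching upper bound, nor the divergence of $\kappa_N$ with fixed walls.

**References**

[1] Z. Rieder, J. L. Lebowitz and E. Lieb, J. Math. Phys. **8**, 1073 (1967).

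[2] A. Casher and J. L. Lebowitz, J. Math. Phys. **12**, 1701 (1971).

[3] T. Verheggen, Commun. Math. Phys. **68**, 69 (1979); O. Ajanki and F. Huveneers, ibid. **301**, 841 (2011).

[4] L. Yang and K. Yang, *Finite heat conduction in 2D lattices*, arXiv:nlin/0107066.

[5] L. Yang, Phys. Rev. Lett. **88**, 094301 (2002); Comment by B. Hu, B.-Q. Jin, L. Wang and H. Yang, ibid. **90**, 119401 (2003).

[6] L. W. Lee and A. Dhar, Phys. Rev. Lett. **95**, 094302 (2005).

[7] A. Chaudhuri, A. Kundu, D. Roy, A. Dhar, J. L. Lebowitz and H. Spohn, Phys. Rev. B **81**, 064301 (2010).

[8] M. Duerinckx and A. Gloria, *Large-scale dispersive estimates for acoustic operators*, arXiv:2304.14046.

[9] S. Armstrong and P. Dario, Commun. Pure Appl. Math. **71**, 1717 (2018), arXiv:1609.09431.

[10] A. Naddaf and T. Spencer, preprint (1998); A. Gloria and F. Otto, Ann. Probab. **39**, 779 (2011).

[11] A. Black, R. Drogin and F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.

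[12] M. Aizenman and G. Grimmett, J. Stat. Phys. **63**, 817 (1991).

[13] C. Garban, G. Pete and O. Schramm, Acta Math. **205**, 19 (2010).

[14] P. B. Allen and J. L. Feldman, Phys. Rev. B **48**, 12581 (1993).

[15] G. Grimmett, *Percolation*, 2nd ed. (Springer, 1999).

[16] P. Bougerol and J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators* (Birkhäuser, 1985).

[17] O. Schramm and J. E. Steif, Ann. Math. **171**, 619 (2010), arXiv:math/0504586.

[18] P. Antal and A. Pisztora, Ann. Probab. **24**, 1036 (1996).
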